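\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\db}{\overline\partial}

\title{Formal connections, Ueda type, and Stein complements of curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $Y$ be a smooth curve in a complex projective surface $X$, whose normal bundle has degree zero and infinite order. The function theory of $U=X\setminus Y$ is governed by the Ueda type of $Y$, which is defined by means of a unitary connection. We prove that its finiteness is nevertheless an algebraic property: the type is infinite if and only if $\cO_X(Y)$ admits an integrable connection, unitary or not, on the formal completion of $X$ along $Y$. The proof rests on an approximation theorem. When the type is finite, the regular $2$-forms on $U$ are dense in the holomorphic ones.

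We deduce an algebraic criterion for the complement of a smooth connected curve in a projective surface over a number field to be Stein. In particular, this property does not depend on the complex embedding of the number field.
\end{abstract}

\maketitle
\setcounter{section}{-1}

\section{Introduction}

\noindent{\bf 0.1.}
Let $X$ be a smooth connected projective surface over $\C$ and $Y\subset X$ a smooth connected curve. We write
\[
U:=X\setminus Y,\qquad N:=\cO_X(Y)|_Y,
\]
and denote by $\widehat X$ the formal completion of $X$ along $Y$. This article concerns a problem which goes back to Hartshorne \cite[VI.3]{Har}: to decide, in algebraic terms, whether $U$ is a Stein manifold.

It is necessary that $U$ contain no complete curve and that $Y^2\geq0$. When $Y^2>0$ this is also sufficient, and $U$ is then affine. When $Y^2=0$, the surface $U$ is never affine, but it may be Stein. Serre's example is the universal vector extension of an elliptic curve, which is biholomorphic to $(\C^*)^2$. Hartshorne asked whether the absence of complete curves is enough in this case as well. It is not, as is shown by the plane blown up at nine suitable points of a cubic (see \cite{Arn,Ue,Br}). There remains the question whether \emph{any} algebraic condition characterizes the Stein case.

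\medskip
\noindent{\bf 0.2.}
The basic results on the case $Y^2=0$ are due to Ueda \cite{Ue}. The line bundle $N$ carries a unique flat unitary connection, and so extends to a flat unitary line bundle near $Y$. The \emph{Ueda type} of $Y$ is the first order $n\in\{1,2,\dots,\infty\}$ at which this extension differs from $\cO_X(Y)$. Ueda proves that $U$ is strongly pseudoconvex when $n$ is finite. When $n=\infty$, and $N$ is torsion or satisfies a Diophantine condition, he proves that $Y$ has neighborhoods with Levi-flat boundary.

The theory was developed further by Neeman \cite{Nee}. Its relation to formal foliations is studied by Claudon, Loray, Pereira and Touzet \cite{CLPT}, and Stein complements in higher dimension by H\"oring and Peternell \cite{HP}.

When $N$ is torsion, its unitary connection has finite monodromy, and these constructions are algebraic. When $N$ has infinite order, they are transcendental. An automorphism of the field $\C$ need not send a unitary connection to a unitary one. Indeed, by a theorem of Bost and K\"unnemann \cite{BK}, the unitary connection on a non-torsion line bundle defined over a number field is never defined over a number field.

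\medskip
\noindent{\bf 0.3.}
Our first result shows that, on a projective surface, unitarity may be dropped from the definition of infinite type. A \emph{regular} form on $U$ will always mean an algebraic one.

\begin{thmA}
Assume that $N$ has degree zero and is not torsion. The following conditions are equivalent.

{\bf U1} The Ueda type of $Y$ is finite.

{\bf U2} The restriction of $\cO_X(Y)$ to $\widehat X$ admits no integrable connection.

{\bf U3} There is a line bundle $L$ on $X$ with $\deg L|_Y\neq0$ such that the class $c_1(L)|_U\in H^2(U,\C)$ is represented by a regular $2$-form.

\noindent Moreover, the map from regular $2$-forms to de Rham cohomology
\begin{equation}\label{dR}
H^0(U,\Omega^2_U)\longrightarrow H^2_{\rm dR}(U)
\end{equation}
is onto if and only if these conditions hold and $U$ contains no complete curve.
\end{thmA}

Since {\bf U2} is algebraic, \emph{the finiteness of the type is preserved by every automorphism of $\C$}. This cannot be seen one order at a time: the implication {\bf U1}$\Rightarrow${\bf U2} is false for germs of complex surfaces (see \ref{germ}). We deduce it from the following theorem.

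\begin{thmB}
Assume that $N$ has degree zero and is not torsion, and that the type of $Y$ is finite. Then every holomorphic $2$-form on $U$ is a limit of regular $2$-forms, uniformly on compact subsets.
\end{thmB}

Neither theorem involves a Diophantine condition. The assumption that $N$ is not torsion is needed in Theorem B, since in Serre's example the regular $2$-forms span a line.

\medskip
\noindent{\bf 0.4.}
Over number fields, we obtain a complete answer to the problem in 0.1.

\begin{thmC}
Assume that $X$ and $Y$ are defined over a number field. Then $U$ is Stein if and only if it contains no complete curve and one of the following conditions holds.

{\bf S1} $Y^2>0$.

{\bf S2} $N$ is torsion.

{\bf S3} $Y^2=0$ and the map \eqref{dR} is onto.

\noindent In particular, if $U$ is Stein for one complex embedding of the number field, it is Stein for all of them.
\end{thmC}

These conditions are sufficient over $\C$. The arithmetic hypothesis serves only to verify Ueda's Diophantine condition in the proof of their necessity. We do not prove necessity for normal bundles which violate that condition, and we do not treat singular curves.

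\medskip
\noindent{\bf 0.5.}
In Section 1 we write the Cauchy--Riemann operator of $X$ in tubular coordinates $(z,w)$ along a curve of type $n$. In Section 2 we show that the $k$-th coefficient of a formal solution of the inhomogeneous Cauchy--Riemann equation is $O(\varepsilon^k k!^{1/n})$ for every $\varepsilon>0$. This is the main step. It uses the fact that the holonomy of $N$ and the periods of the Ueda class generate a non-commutative group of motions of the plane, containing an irrational rotation.

In Section 3 we construct a plurisubharmonic exhaustion of $U$ of growth exactly $|w|^{-n}$. This refines the construction of \cite[Theorem 1]{Ue}, which gives every exponent greater than $n$. The two estimates match, and Theorem B follows by duality. Theorems A and C are proved in Sections 4 and 5.

\section{Neighborhoods of curves of self-intersection zero}

In Sections 1 to 4 we assume that $Y^2=0$.

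\subsection{Flat unitary bundles}\label{flat}
We fix a hermitian metric of area $1$ on $Y$. We denote by $\|\cdot\|$ the $L^2$-norm on $Y$, and by $L^2_1$ the first Sobolev space. The connection of a flat unitary bundle is written $d=\partial+\db$. By Stokes' formula, any section $g$ of class $L^2_1$ satisfies
\begin{equation}\label{stokes}
\|\partial g\|=\|\db g\|.
\end{equation}
This also holds when the fiber is a Hilbert space.

Every flat unitary line bundle is isomorphic to the trivial bundle with a connection $d+i\alpha$, where $\alpha$ lies in a fixed compact set of real harmonic $1$-forms. In this sense, any sequence $(P_\nu)$ of such bundles has a subsequence converging to some $P$. Suppose that $g_\nu$ is a section of $P_\nu\otimes N^j$, with $j$ fixed and $\|g_\nu\|+\|\db g_\nu\|$ bounded. By \eqref{stokes} and Rellich's lemma, a further subsequence converges to a section of $P\otimes N^j$, strongly in $L^2$ and weakly in $L^2_1$. If $\|\db g_\nu\|\to0$, the limit is flat.

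\subsection{The Ueda type and formal connections}\label{type}
We recall the definition from \cite{Ue}. There are local holomorphic equations $W_i$ of $Y$ whose ratios restrict on $Y$ to constants $t_{ij}$ of modulus $1$. Suppose that they satisfy
\begin{equation}\label{ueda}
W_i=t_{ij}W_j\bigl(1+O(W_j^n)\bigr).
\end{equation}
The coefficients of $W_j^n$ in the parenthesis define a class in $H^1(Y,N^{-n})$. If this class is non-zero, the type is $n$. If it vanishes, the $W_i$ may be corrected by terms of order $n+1$ so that \eqref{ueda} holds for $n+1$. The type is infinite when this process never stops.

Let $s$ be the canonical section of $\cO_X(Y)$. The formula $\nabla s=\eta\otimes s$ identifies integrable connections on $\cO_X(Y)|_{\widehat X}$ with closed formal $1$-forms $\eta$ having a logarithmic pole of residue $1$ along $Y$. By GAGA on the infinitesimal neighborhoods of $Y$, it is immaterial whether $\widehat X$ is formed in the algebraic or the analytic category.

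When the type is infinite, the successive corrections converge to formal equations with $W_i=t_{ij}W_j$. Then $\eta=dW_i/W_i$ defines an integrable connection, whose restriction to $Y$ is the unitary connection of $N$. Hence {\bf U2} implies {\bf U1}.

\subsection{The Cauchy--Riemann operator in tubular coordinates}\label{tub}
From here to the end of Section 3, the type is a finite integer $n$.

\subsubsection{}
A neighborhood of $Y$ may be identified with a disc bundle in $N$ by a diffeomorphism which is holomorphic on the fibers and induces the identity on $Y$ and on $N$. To see this, embed $X$ in a projective space. For $y\in Y$, the orthogonal projection to the embedded tangent plane defines a local biholomorphism $(X,y)\to(T_yX,0)$, tangent to the identity and smooth in $y$. It suffices to restrict its inverse to the orthogonal complement of $T_yY$.

Let $z$ be a local holomorphic coordinate on $Y$, and $w$ the fiber coordinate in a flat unit frame of $N$. Thus $w$ is defined up to a constant of modulus $1$, and a section $f_k$ of $N^{-k}$ defines a function $f_kw^k$. Local holomorphic coordinates on $X$ may be chosen of the form $Z=z+O(w)$ and $W=w+O(w^2)$. They are smooth in $z$ and holomorphic in $w$. Solving the linear equations $DZ=DW=0$, we find that $T^{0,1}X$ is spanned by $\partial/\partial\overline w$ and a vector field
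\[
D=\frac{\partial}{\partial\overline z}+b\,\frac{\partial}{\partial z}+a\,w\frac{\partial}{\partial w},
\]
where $a$ and $b$ are smooth, holomorphic in $w$, and vanish for $w=0$. The operator $d\overline z\otimes D$ is globally defined. We denote it also by $D$, and use the same letter for a $(0,1)$-form on $Y$ and for its local coefficient.

\subsubsection{}
Take equations $W_i$ as in \eqref{ueda}, normalized so that $W_i=w+O(w^2)$. Their Taylor polynomials of degree $n$ in $w$ patch to a fiberwise polynomial self-map of $N$, which we use as a new coordinate $w$. Then
\[
W_i=w\bigl(1+\varphi_iw^n+O(w^{n+1})\bigr),
\]
where the $\varphi_i$ are smooth local sections of $N^{-n}$ whose differences form Ueda's cocycle. The equation $DW_i=0$ gives $a=uw^n+O(w^{n+1})$, with $u=-\db\varphi_i$.

Replacing $w$ by $w(1+\psi w^n)$, for a smooth section $\psi$ of $N^{-n}$, changes $u$ by $\db\psi$. We may therefore take $u$ harmonic. In summary,
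\begin{equation}\label{normal}
a=uw^n+\sum_{j>n}a_jw^j,\qquad b=\sum_{j\geq1}b_jw^j,
\end{equation}
where \emph{$u$ is a $d$-closed $(0,1)$-form with values in $Q:=N^{-n}$, which is not $\db$-exact}. By Cauchy's inequalities, the sup norms of $a_j$ and $b_j$ grow at most exponentially.

\section{Formal solutions of the Cauchy--Riemann equation}

In this section $N$ is not torsion.

\subsection{Statement of the estimate}

\begin{proposition}\label{gevrey}
Let $c=\sum_{k\geq0}c_kw^k$, where $c_k$ is a smooth $(0,1)$-form on $Y$ with values in $N^{-k}$ and $\|c_k\|$ grows at most exponentially. Let $f=\sum_{k\geq0}f_kw^k$ be a formal series with smooth coefficients such that $Df=c$. Then
\[
\lim_{k\to\infty}\left(\frac{\|f_k\|+\|\partial f_k\|}{k!^{1/n}}\right)^{1/k}=0.
\]
\end{proposition}

We shall first bound this sequence by a coercivity estimate. We shall then show, by rescaling, that a positive upper limit would produce a non-zero bounded solution of a model equation. The next two lemmas provide the estimate and rule out such a solution.

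\subsection{A coercivity estimate}
The operator $\db$ on $N^{-k}$ has no uniformly bounded left inverse, because $N^{-k}$ comes arbitrarily close to the trivial bundle. The Ueda class removes this difficulty.

\begin{lemma}\label{coercive}
There is a constant $C$ such that, for every flat unitary line bundle $P$ and all smooth sections $g$ of $P$ and $h$ of $P\otimes Q$,
\[
\|g\|+\|\db h\|\leq C\bigl(\|\db g\|+\|\db h+ug\|\bigr).
\]
\end{lemma}

\begin{proof}
It is enough to bound $\|g\|$. If this is impossible, there are $(P_\nu,g_\nu,h_\nu)$ with $\|g_\nu\|=1$ for which both norms on the right tend to zero. By \ref{flat}, we may assume that $P_\nu\to P$ and that $g_\nu$ converges to a non-zero flat section $g$. In particular $P$ is trivial.

The norms $\|\db h_\nu\|$ are bounded. So are the norms $\|h_\nu\|$, since otherwise a subsequence of $h_\nu/\|h_\nu\|$ would converge to a non-zero flat section of the non-trivial bundle $P\otimes Q$. A weak limit $h$ of the $h_\nu$ then satisfies $u=-\db(h/g)$. This is absurd, as $u$ is not $\db$-exact.
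\end{proof}

\subsection{The model equation}

\begin{lemma}\label{liouville}
Let $P$ be a flat unitary line bundle and $\lambda>0$. For $j\in\Z$, let $G_j$ be an $L^2_1$-section of $P\otimes Q^j$. If $\sup_j\|G_j\|<\infty$ and
\begin{equation}\label{model}
\db G_j+\lambda uG_{j-1}=0\qquad(j\in\Z),
\end{equation}
then all the $G_j$ vanish.
\end{lemma}

\begin{proof}
Let $\widetilde Y$ be the universal cover of $Y$, with group $\Gamma$. Sections of $P$ and $Q$ are functions on $\widetilde Y$ with unitary multipliers $\chi$ and $q$. The group $q(\Gamma)$ is infinite, hence dense in the unit circle $S^1$. As $u$ is closed of type $(0,1)$, we have $u=dh$ on $\widetilde Y$, with $h$ antiholomorphic and
\[
h(\gamma z)=q(\gamma)h(z)+p(\gamma),\qquad p(\gamma)\in\C.
\]
Let $d\tau$ be the Haar probability measure of $S^1$. The formula
\[
(\varpi(\gamma)\kappa)(\tau)=\chi(\gamma)\,e^{2i\lambda\,{\rm Im}(\tau p(\gamma))}\,\kappa(q(\gamma)\tau)
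\]
defines a unitary representation of $\Gamma$ on $L^2(S^1)$.

Suppose that some $G_j$ is non-zero. We first show that $\varpi$ has almost invariant vectors, by the cut-off argument familiar from Shnol's theorem. For $\varepsilon>0$, define $K_\varepsilon:\widetilde Y\to L^2(S^1)$ by
\[
K_\varepsilon(z)(\tau)=e^{2i\lambda\,{\rm Im}(\tau h(z))}\sum_{j\in\Z}e^{-\varepsilon|j|}G_j(z)\tau^j .
\]
We have $K_\varepsilon(\gamma z)=\varpi(\gamma)K_\varepsilon(z)$. By \eqref{model} and \eqref{stokes}, the $G_j$ are bounded in $L^2_1$. So $K_\varepsilon$ is a non-zero $L^2_1$-section of the flat Hilbert bundle attached to $\varpi$. Since $\overline h$ is holomorphic, \eqref{model} gives
\[
\db K_\varepsilon=e^{2i\lambda\,{\rm Im}(\tau h)}\,\lambda u\sum_j\bigl(e^{-\varepsilon|j|}-e^{-\varepsilon|j+1|}\bigr)G_j\tau^{j+1}.
\]
Hence $\|dK_\varepsilon\|=O(\varepsilon)\|K_\varepsilon\|$, by \eqref{stokes}.

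Rescale $K_\varepsilon$ to have norm $1$, and let $\kappa_\varepsilon\in L^2(S^1)$ be its mean over a relatively compact fundamental domain. By the Poincar\'e inequality on discs in $\widetilde Y$, the difference $K_\varepsilon-\kappa_\varepsilon$ tends to zero in $L^2_{\rm loc}$ as $\varepsilon\to0$. It follows that the norm of $\kappa_\varepsilon$ tends to $1$, and that
\begin{equation}\label{almost}
\varpi(\gamma)\kappa_\varepsilon-\kappa_\varepsilon\longrightarrow0\qquad(\gamma\in\Gamma).
\end{equation}

By \eqref{almost}, any weak limit of the measures $|\kappa_\varepsilon|^2d\tau$ is a probability measure invariant under $q(\Gamma)$. It is therefore $d\tau$. If $\gamma$ is a commutator, then $\chi(\gamma)=q(\gamma)=1$, and \eqref{almost} yields
\[
\int_{S^1}\bigl|e^{2i\lambda\,{\rm Im}(\tau p(\gamma))}-1\bigr|^2d\tau=0,
\]
so that $p(\gamma)=0$. Thus the affine maps $\zeta\mapsto q(\gamma)\zeta+p(\gamma)$ commute. One of them has a unique fixed point $\zeta_0$, which is then fixed by all. Consequently $h-\zeta_0$ is a section of $Q$, and $u=\db(h-\zeta_0)$, a contradiction.
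\end{proof}

\subsection{Proof of Proposition \ref{gevrey}}

\subsubsection{A first bound}
Put $f_k=0$ for $k<0$. By \eqref{normal}, the equation $Df=c$ reads
\begin{equation}\label{Ek}
\db f_k+(k-n)uf_{k-n}=R_k,
\end{equation}
where
\[
R_k:=c_k-\sum_{i=1}^k\bigl(b_i\,\partial f_{k-i}+(k-i-n)a_{n+i}f_{k-i-n}\bigr).
\]
Set
\[
x_k:=\|\partial f_k\|+\|(k-n)f_{k-n}\|,\qquad m_k:=k!^{1/n},\qquad s_k:=\frac{\|f_k\|+\|\partial f_k\|}{m_k},
\]
with $s_k:=0$ for $k<0$. For a suitable constant $C$,
\begin{equation}\label{Rk}
\|R_k\|\leq C^{k+1}+\sum_{i=1}^kC^ix_{k-i}.
\end{equation}
Apply Lemma \ref{coercive} to $g=(k-n)f_{k-n}$ and $h=f_k$. After enlarging $C$, we get
\[
x_k\leq Ck\,x_{k-n}+\sum_{i=1}^kC^ix_{k-i}+C^{k+1}\qquad(k>n).
\]
Choose $B>C$ with $nCB^{-n}+\sum_{i\geq1}(C/B)^i\leq1/2$. Since $km_{k-n}\leq nm_k$, induction gives $x_k\leq B_0B^km_k$ for $B_0$ large enough. As $k\|f_k\|\leq x_{k+n}$, we conclude that
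\[
\sigma:=\limsup s_k^{1/k}<\infty .
\]

\subsubsection{Choice of a sequence of indices}
Assume that $\sigma>0$, and put $v_k:=s_k\sigma^{-k}$. Let $0<\varepsilon\leq1$. We have $v_l\leq C_\varepsilon e^{\varepsilon l/4}$ for all $l$, and $v_K\geq e^{-\varepsilon K/4}$ for infinitely many $K$. For such a $K$, let $k$ maximize $l\mapsto v_le^{-\varepsilon|l-K|}$. Then
\[
v_l\leq v_ke^{\varepsilon|l-k|}\ \text{ for all }l,\qquad v_k\geq e^{-\varepsilon K/4+\varepsilon|k-K|}.
\]
If $k<K/2$, the second inequality gives $C_\varepsilon e^{\varepsilon K/8}\geq e^{\varepsilon K/4}$. So, for large $K$, we have $k\geq K/2$ and $v_k\geq e^{-k}$. Taking $\varepsilon=1/\nu$, we obtain indices $k_\nu\to\infty$ with
\begin{equation}\label{pick}
v_{k_\nu+j}\leq e^{|j|/\nu}v_{k_\nu}\quad(j\in\Z),\qquad v_{k_\nu}\geq e^{-k_\nu}.
\end{equation}

\subsubsection{Passage to the limit}
Fix $j\in\Z$. For large $\nu$, write $k=k_\nu+j$ and define
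\[
g^\nu_j:=\frac{f_k}{m_k\,\sigma^k\,v_{k_\nu}}.
\]
Then $\|g^\nu_j\|+\|\db g^\nu_j\|$ is at most $e^{|j|/\nu}$, and equals $1$ for $j=0$. Equation \eqref{Ek} becomes
\begin{equation}\label{rescaled}
\db g^\nu_j+\frac{(k-n)m_{k-n}}{m_k}\,\sigma^{-n}u\,g^\nu_{j-n}=\frac{R_k}{m_k\sigma^kv_{k_\nu}},
\end{equation}
and the fraction on the left tends to $1$.

We claim that the right-hand side tends to $0$ in $L^2$. We have $x_l\leq m_l(s_l+s_{l-n})$ for all $l\geq0$, and $m_{k-i}/m_k\leq(k\,(i-1)!)^{-1/n}$ for $1\leq i\leq k$. By \eqref{Rk} and \eqref{pick}, its norm is therefore at most
\[
\frac{C^{k+1}e^{k_\nu}}{m_k\sigma^k}+C_j\,k^{-1/n}\sum_{i\geq1}\frac{(eC/\sigma)^i}{(i-1)!^{1/n}},
\]
with $C_j$ independent of $\nu$. This proves the claim.

By \ref{flat} and a diagonal argument, we may assume that $N^{-k_\nu}\to P$ and that each sequence $(g^\nu_{nj})_\nu$ converges to a section $G_j$ of $P\otimes Q^j$. These sections have norm at most $1$ and satisfy \eqref{model} with $\lambda=\sigma^{-n}$. They vanish by Lemma \ref{liouville}. Thus $g^\nu_0$ and $g^\nu_{-n}$ tend to $0$ in $L^2$, and so does $\db g^\nu_0$ by \eqref{rescaled}. This contradicts $\|g^\nu_0\|+\|\db g^\nu_0\|=1$. Hence $\sigma=0$. \qed

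\section{Approximation by regular 2-forms}

We write $\partial_X$ and $\db_X$ for the operators of the complex surface $X$.

\subsection{An exhaustion of critical growth}
In this paragraph $N$ may be torsion.

\begin{proposition}\label{psh}
There is a smooth plurisubharmonic exhaustion $\Phi\geq0$ of $U$, strictly plurisubharmonic outside a compact set, such that $|w|^n\Phi\to1$ along $Y$.
\end{proposition}

\begin{proof}
We use functions and forms which, like $w^{-n}$, take values in a flat unitary line bundle near $Y$. The \emph{horizontal part} of a form is its restriction to the local surfaces $w={\rm const}$. Its Taylor coefficients in $(w,\overline w)$ are forms on $Y$ with values in powers of $N$.

\emph{Step 1: correction of $w^{-n}$.} The form $\db_X(w^{-n})$ vanishes on $\partial/\partial\overline w$ and takes the value $-naw^{-n}$ on $D$. So it is smooth across $Y$, and restricts to $-nu$ on $Y$. We claim that there are smooth sections $h_{pq}$ of $N^{q-p-n}$ such that, for
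\[
\xi:=w^{-n}+\sum_{1\leq p+q\leq n}h_{pq}\,w^p\overline w^q,
\]
the horizontal part of the smooth form $\partial_X\db_X\xi=d\db_X\xi$ is $O(|w|^{n+1})$.

For any choice of the $h_{pq}$, the Taylor coefficients of this horizontal part are $d$-exact $2$-forms on $Y$. By Hodge theory, they lie in the image of $\partial\db$. When all $h_{pq}$ vanish, the constant term is $-n\,du=0$. The horizontal parts of $\db_Xw$ and of $\db_X\overline w=d\overline w-\overline{\db_Xw}$ are $O(|w|^{n+1})$. Hence adding $h_{pq}w^p\overline w^q$ to $\xi$ changes the horizontal part of $d\db_X\xi$ by
\[
(\partial\db h_{pq})\,w^p\overline w^q+O(|w|^{p+q+1}).
\]
The claim follows by induction on $p+q$.

\emph{Step 2: derivatives of $\xi$.} We work in a finite atlas of $Y$, with $w\neq0$ small. For a vector $v=v_1\overline D+v_2\,\partial/\partial w$ of type $(1,0)$, put
\[
|v|_*^2:=|v_1|^2+|d\xi(v)|^2.
\]
Since $d\xi(v)=v_2(-nw^{-n-1}+O(1))+O(|w||v_1|)$, we have $|v_2|=O(|w|^{n+1}|v|_*)$. In view of \eqref{normal}, the vector $v$ then differs from a horizontal complex vector by $O(|w|^{n+1}|v|_*)$. It follows that
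\begin{equation}\label{derxi}
d\xi(\overline v)=-nu\,\overline v_1+O(|w||v|_*),\qquad
\partial_X\db_X\xi(v,\overline v)=O(|w|^{n+1}|v|_*^2).
\end{equation}

\emph{Step 3: the Levi form.} The function $t:=|\xi|$ is globally defined and equivalent to $|w|^{-n}$. Let $\delta:=1/(2n)$. For large $t$, the function $F=t-t^{1-\delta}$ of $\xi\in\C$ has gradient of norm at most $1$, and real Hessian at least $\delta(1-\delta)t^{-1-\delta}$. By the chain rule, its Levi form on $X$ satisfies
\[
{\mathcal L}F(v)\geq\tfrac12\delta(1-\delta)t^{-1-\delta}\bigl(|d\xi(v)|^2+|d\xi(\overline v)|^2\bigr)-|\partial_X\db_X\xi(v,\overline v)|.
\]
As $t^{1+\delta}|w|^{n+1}\to0$, we deduce from \eqref{derxi} that, for some $c_0>0$,
\[
t^{1+\delta}{\mathcal L}F(v)\geq c_0\bigl(|d\xi(v)|^2+|u|^2|v_1|^2\bigr)-o(1)|v|_*^2 .
\]

The form $\overline u$ is holomorphic and non-zero, so it has finitely many zeros. Choose a smooth real function $\phi$ on $Y$ with $\phi_{z\overline z}>0$ at these points. By Step 2,
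\[
t^{1+\delta}{\mathcal L}(\phi\,t^{-1-\delta})(v)=\phi_{z\overline z}|v_1|^2+o(1)|v|_*^2,
\]
since each term in which $t^{-1-\delta}$ is differentiated gains a factor $t^{-1}$. For small $\varepsilon>0$ we have $c_0|u|^2+\varepsilon\phi_{z\overline z}>0$ on $Y$. Then $F+\varepsilon\phi\,t^{-1-\delta}$ is strictly plurisubharmonic near $Y$.

Compose this function with a smooth convex non-decreasing function which vanishes up to a large value and has slope $1$ at infinity. The extension by zero is the required $\Phi$.
\end{proof}

\subsection{Forms of exponential type}
We say that a holomorphic $2$-form $\Omega$ on $U$ is \emph{of exponential type} if $\int_U\Omega\wedge\overline\Omega\,e^{-M\Phi}<\infty$ for some $M>0$.

\begin{lemma}\label{runge}
The forms of exponential type are dense in the space of holomorphic $2$-forms on $U$.
\end{lemma}

\begin{proof}
This is H\"ormander's argument for Runge approximation. Let $\Omega_0$ be holomorphic, and let $A$ be so large that $\Phi$ is strictly plurisubharmonic on $\{\Phi\geq A\}$. Choose a compactly supported function $\rho$ equal to $1$ on $\{\Phi\leq A+1\}$. Let $\Psi$ be a smooth convex function of $\Phi$, which vanishes for $\Phi\leq A$, is at least $1$ for $\Phi\geq A+1$, and is affine at infinity.

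The manifold $U$ is K\"ahler and weakly pseudoconvex. The weights $\Phi+M\Psi$ are plurisubharmonic, and uniformly strictly so on the support of $\db_X\rho$. The $L^2$-estimate for $(2,1)$-forms \cite[VIII.6.1]{Dem} provides $(2,0)$-forms $v_M$ with
\[
\db_Xv_M=\db_X\rho\wedge\Omega_0,\qquad\int_Uv_M\wedge\overline v_M\,e^{-\Phi-M\Psi}=O(e^{-M}).
\]
The holomorphic forms $\rho\Omega_0-v_M$ are of exponential type, and converge to $\Omega_0$ on $\{\Phi<A\}$ as $M\to\infty$.
\end{proof}

\subsection{Proof of Theorem B}
Let $\ell$ be a continuous linear form on the space of holomorphic $2$-forms on $U$ which vanishes on the regular ones. By the Hahn--Banach theorem and Lemma \ref{runge}, it suffices to show that $\ell$ vanishes on the forms of exponential type.

\subsubsection{From $\ell$ to a formal solution}
The linear form $\ell$ is given by a current with compact support. Using a partition of unity and the mean value property in charts, we may write
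\[
\ell(\Omega)=\int_U\Omega\wedge\Theta,
\]
where $\Theta$ is a smooth $(0,2)$-form with compact support in $U$.

For $k\geq0$, let ${\mathcal B}_k$ be the set of smooth $(0,1)$-forms $\beta$ on $X$ with $\db_X\beta=\Theta$ which are locally of the form $W^k$ times a smooth form, $W$ being an equation of $Y$. Since $\ell$ kills $H^0(X,K_X(kY))$, Serre duality shows that ${\mathcal B}_k$ is not empty. Modulo $\db_X$-exact forms, the ${\mathcal B}_k$ form a decreasing sequence of non-empty affine subspaces of a torsor under $H^1(X,\cO_X)$. This torsor is finite-dimensional, so they have a common point. We thus obtain $\beta\in{\mathcal B}_0$ and smooth functions $F_k$ such that
\begin{equation}\label{beta}
\beta-\db_XF_k=O(|w|^k)\qquad(k\geq0).
\end{equation}

We may subtract a common smooth function from all the $F_k$, and its $\db_X$ from $\beta$. The Cauchy transform along the fibers of $N$, applied after a radial cut-off, commutes with rotations of $w$. Using it, we may assume that $\beta(\partial/\partial\overline w)=0$ near $Y$. As $\db_X\beta=0$ near $Y$ and $D$ commutes with $\partial/\partial\overline w$, the coefficient $c:=\beta(D)$ is then holomorphic in $w$.

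Let $f^{(k)}$ be the Taylor polynomial of $F_k$ of degree less than $k$, with $\overline w$ set equal to $0$. By \eqref{beta}, $Df^{(k)}\equiv c$ modulo $w^k$. Since $H^0(Y,N^{-j})=0$ for $j\geq1$, this congruence determines $f^{(k)}$ up to a constant. After adjusting the constants, the $f^{(k)}$ are the truncations of a single formal solution $f=\sum f_kw^k$ of $Df=c$.

\subsubsection{Truncation of the formal solution}
Let $\Omega$ be of exponential type, and put $T_p:=\sum_{l\leq p}f_lw^l$. We have $\Omega\wedge\Theta=d(\Omega\wedge\beta)$ and $\Omega\wedge\db_XT_p=d(T_p\Omega)$. So, for small $r$, Stokes' formula gives
\[
\ell(\Omega)=\pm\int_{|w|=r}\Omega\wedge(\beta-\db_XT_p).
\]
Near $Y$, the form $\beta-\db_XT_p$ vanishes on $\partial/\partial\overline w$ and takes the value $c-DT_p$ on $D$. Averaging over the radii in $[r,2r]$, we obtain
\begin{equation}\label{CS}
|\ell(\Omega)|\leq Cr^{-1}\,\|\Omega\|_{L^2(S_r)}\,\|c-DT_p\|_{L^2(S_r)},
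\end{equation}
where $S_r:=\{r\leq|w|\leq2r\}$. By Proposition \ref{psh}, there is an $M$ such that
\[
\|\Omega\|_{L^2(S_r)}=O\bigl(\exp(Mr^{-n})\bigr).
\]

With $a_n=u$ and $a_j=0$ for $j<n$, we have
\[
c-DT_p=\sum_{k>p}\Bigl(c_k-\sum_{l\leq p}(b_{k-l}\,\partial f_l+l\,a_{k-l}f_l)\Bigr)w^k .
\]
Fix $\varepsilon>0$. By Proposition \ref{gevrey}, for $p\geq\varepsilon^{-n}$ and $l\leq p$,
\[
\|f_l\|+\|\partial f_l\|\leq C_\varepsilon(\varepsilon p^{1/n})^p.
\]
The coefficient of $w^k$ above therefore has norm at most $C'_\varepsilon\,p^2C_1^k(\varepsilon p^{1/n})^p$, where $C_1$ does not depend on $\varepsilon$. Take
\[
r:=(2eC_1\varepsilon p^{1/n})^{-1}.
\]
For large $p$, summing the geometric series gives $\|c-DT_p\|_{L^2(S_r)}=O(p^2e^{-p})$. Hence, by \eqref{CS},
\[
|\ell(\Omega)|=O\Bigl(p^3\exp\bigl(M(2eC_1\varepsilon)^np-p\bigr)\Bigr).
\]
We choose $\varepsilon$ with $M(2eC_1\varepsilon)^n<1$ and let $p\to\infty$. This gives $\ell(\Omega)=0$. \qed

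\section{The algebraic characterization of finite type}

\subsection{Proof of Theorem A}
The implication {\bf U2}$\Rightarrow${\bf U1} was obtained in \ref{type}.

\subsubsection{{\bf U1} implies {\bf U3}}\label{onethree}
By Proposition \ref{psh}, $U$ is strongly pseudoconvex. By Grauert's theorems \cite{Gr}, it contains finitely many compact irreducible curves $A_i$, their intersection matrix is negative definite, and contracting the connected components of $A:=\bigcup A_i$ yields a Stein space. The Leray spectral sequence of this contraction and Cartan's Theorem B give isomorphisms in analytic cohomology
\[
H^q(U,\Omega^p)\stackrel{\sim}{\longrightarrow}\varinjlim_{V\supset A}H^q(V,\Omega^p)\qquad(q\geq1),
\]
where $V$ runs over the open neighborhoods of $A$. By the five lemma, the same holds for the hypercohomology group ${\mathbb H}^2$ of the complex ${\mathcal K}:=[\cO\to\Omega^1]$.

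Now consider the exact sequence
\[
H^0(U^{\rm an},\Omega^2)\longrightarrow H^2(U,\C)\longrightarrow{\mathbb H}^2(U,{\mathcal K}).
\]
A class in $H^2(U,\C)$ of degree zero on every $A_i$ vanishes on a neighborhood of $A$. Its image on the right is therefore zero, and it is represented by a holomorphic $2$-form. The first map is continuous and has a finite-dimensional target. By Theorem B, the regular $2$-forms have the same image as the holomorphic ones. Thus \emph{every class of degree zero on all the $A_i$ is represented by a regular $2$-form}.

Let $H$ be an ample divisor. There are rational numbers $q_i$ such that $H+\sum q_iA_i$ is orthogonal to every $A_i$. Its degree on $Y$ is $H\cdot Y>0$. An integral multiple defines the line bundle required in {\bf U3}.

\subsubsection{{\bf U3} implies {\bf U2}}
Let $\omega$ be a smooth closed form on $X$ representing $c_1(L)$, and $\Omega$ a regular $2$-form on $U$ with the same class on $U$. The complex of smooth forms with poles along $Y$ is a fine resolution of $\Omega_X^\bullet(*Y)$, so it computes $H^*(U,\C)$ by \cite{Gro}. Hence $\omega=\Omega+d\gamma$ on $U$, where $\gamma$ is locally a smooth form divided by a power of an equation of $Y$.

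Suppose that {\bf U2} fails, and let $\eta$ be the corresponding closed formal logarithmic form. Patch local holomorphic truncations of $\eta$ of high order by a partition of unity, and cut off away from $Y$. We obtain a $(1,0)$-form $\widetilde\eta$ on $U$ which defines a smooth connection on $\cO_X(Y)$. Its curvature $d\widetilde\eta$ has no $(0,2)$-component, and vanishes along $Y$ to an order as high as we wish. Consequently
\[
-2\pi i\deg L|_Y=\int_X\omega\wedge d\widetilde\eta=\int_U\Omega\wedge d\widetilde\eta+\int_Ud(\gamma\wedge d\widetilde\eta)=0.
\]
Here the first integral over $U$ vanishes by type, and the second by Stokes' formula. This contradicts {\bf U3}.

\subsubsection{The last assertion}
If {\bf U1} holds and $U$ contains no complete curve, then \eqref{dR} is onto by \ref{onethree}. Conversely, if \eqref{dR} is onto, then {\bf U3} holds with $L$ ample. A regular $2$-form restricts to zero on any curve, whereas $L$ has positive degree on complete curves. So $U$ contains none. \qed

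\subsection{The role of projectivity}\label{germ}
Let $Y$ have genus at least $2$, and let $N$ be a non-torsion line bundle of degree zero. Choose a holomorphic $1$-form $\theta$ and a point $y$ which is neither a zero of $\theta$ nor a base point of $K_Y\otimes N$. The total space of $N$ carries the closed logarithmic form $dw/w+\theta$. Over a coordinate disc centered at $y$, this form is $dw'/w'$, with $w':=w\exp\int_y^z\theta$.

Cut a thin neighborhood of the zero section over a circle around $y$, and glue it back by
\[
(z,w')\longmapsto(z+w'/z,\,w').
\]
The closed form is preserved, so $\cO(Y)$ has an integrable connection on the resulting germ of surface. On the other hand, the ratio of the functions $w$ on the two sides is $1\pm w\,\theta(\partial/\partial z)/z+O(w^2)$, up to terms holomorphic at $y$ in the coefficient of $w$. By Serre duality, this principal part has a non-zero class in $H^1(Y,N^{-1})$. The type is therefore $1$.

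Thus {\bf U1} holds and {\bf U2} fails. By Theorem A, this germ is not even formally isomorphic to the neighborhood of a curve in a projective surface.

\section{Surfaces over number fields}

In this section $X$ and $Y$ are defined over a number field $K\subset\C$.

\subsection{Proof of Theorem C}
We use two known results. The first is \cite[Theorem 3]{Ue}. In it, the distance is that of a translation-invariant Riemannian metric on ${\rm Pic}^0(Y)$.

\begin{theorem}[Ueda]\label{uedathm}
Assume that $Y^2=0$ and that the type is infinite. Assume further that $N$ is torsion, or that $-\log{\rm dist}(N^k,\cO_Y)=O(\log k)$. Then $Y$ has local holomorphic equations with $W_i=t_{ij}W_j$, for constants $t_{ij}$ of modulus $1$.
\end{theorem}

The second is a special case of Gaudron's lower bound for linear forms in logarithms \cite{Ga}.

\begin{theorem}[Gaudron]\label{gaudron}
Let $G$ be an abelian variety over $K$, with a fixed $K$-basis of its Lie algebra. Let $v\in{\rm Lie}\,G(\C)$ satisfy $\exp v\in G(K)$. There is a constant $\kappa$ such that, for every linear form $\Lambda$ with integer coefficients bounded by $B\geq2$, either $\Lambda(v)=0$ or $|\Lambda(v)|\geq B^{-\kappa}$.
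\end{theorem}

\subsubsection{The Diophantine condition}
Suppose that $N$ has degree zero and infinite order. Let $J$ be the Jacobian of $Y$, of dimension $g$. Choose a logarithm $v_0$ of $N\in J(K)$ and a basis $v_1,\dots,v_{2g}$ of the period lattice. The distance from $N^k$ to $\cO_Y$ is the norm of a non-zero vector $kv_0-\sum k_iv_i$, with integers $k_i=O(k)$.

Each coordinate of this vector is an integral linear form in $(v_0,\dots,v_{2g})$. Theorem \ref{gaudron}, applied to $G=J^{2g+1}$, shows that $N$ satisfies the condition in Theorem \ref{uedathm}.

\subsubsection{Conclusion}
A Stein manifold has no complete curve, so we may assume that $U$ has none. If $Y^2>0$, then $Y$ is ample by Nakai's criterion, and $U$ is affine. If $Y^2<0$, then $Y$ contracts to a point of a normal compact surface \cite{Gr}. All holomorphic functions on $U$ are then constant, and $U$ is not Stein.

Let $Y^2=0$. If the type is finite, $U$ is strongly pseudoconvex by Proposition \ref{psh}. Having no compact curve, it is Stein. If the type is infinite, Theorem \ref{uedathm} applies. For small $r$, the compact set $\{|W_i|=r\}\subset U$ is then a union of complex curves. By the maximum principle, $U$ carries no strictly plurisubharmonic function, and is not Stein. Thus $U$ is Stein exactly when the type is finite.

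If $N$ has finite order $m$, the type must be finite. Otherwise the functions $W_i^m$ would patch, and their level sets would be complete curves in $U$. If $N$ has infinite order, Theorem A shows that the type is finite exactly when \eqref{dR} is onto.

Finally, the conditions of the theorem are algebraic and invariant under extension of algebraically closed fields. They do not depend on the embedding of $K$. \qed

\subsection{A complement}
Over number fields, finite type may also be detected by formal $1$-forms without poles.

\begin{proposition}
Assume that $N$ has degree zero and is not torsion. If $\widehat X$ carries no non-zero closed $1$-form, then the type of $Y$ is finite.
\end{proposition}

\begin{proof}
Suppose that the type is infinite, and let $\nabla$ be the integrable connection constructed in \ref{type}. Two integrable connections on a line bundle differ by a closed $1$-form. So $\nabla$ is the only one, and it is invariant under ${\rm Aut}(\C/K)$. Its restriction to $Y$ is then a connection on $N$ which is defined over $K$ and unitary over $\C$. By \cite[Theorem 3.2.5]{BK}, a line bundle with such a connection, on a smooth projective geometrically connected variety over a number field, is torsion. This contradicts the assumption on $N$.
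\end{proof}

\end{document}
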